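\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remarks}
\numberwithin{equation}{prop}

\renewcommand{\sp}{\mathrm{sp}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\A}{\mathbb{A}}
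\newcommand{\DD}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\hdag}{{}^{\dag}}
\newcommand{\RG}{\mathbb{R}\underline{\Gamma}^{\dag}}

\begin{document}
\title{A characterization of overholonomic arithmetic $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p>0$. We prove that an overconvergent isocrystal on a smooth $k$-variety is overholonomic if and only if none of its exponents along curves is a Liouville number. We assume no Frobenius structure, no logarithmic extension and no condition on differences of exponents. We deduce that, on a variety, a complex which is overcoherent after any base change is overholonomic as soon as its dual is overcoherent. Finally, we show that overholonomicity is not stable under tensor products: the external product with a given complex preserves it exactly when the exponents of that complex are rational.
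\end{abstract}

\tableofcontents

\section*{Introduction}

On a variety over a field of characteristic $p$, every lisse $\ell$-adic sheaf is constructible, and constructibility survives the six operations of Grothendieck. In $p$-adic cohomology the lisse objects are the overconvergent isocrystals, and the operations are those of Berthelot's arithmetic $\D$-modules \cite{Be96,Be02}. Here not every lisse object has good finiteness properties. The classical example is $t^\alpha$, where $\alpha\in\Z_p$ is too well approximated by integers.

To obtain stable coefficients, Caro introduced overholonomic complexes in \cite{C09}. They are defined by infinitely many conditions, the $r$-overholonomicity for $r\ge0$, which ask that coherence survive longer and longer chains of inverse images, localizations and duals. He proved their stability under five operations and showed that unit-root overconvergent $F$-isocrystals are overholonomic \cite[7.4, 7.5]{C09}. He left stability under tensor products as a conjecture.

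Caro and Tsuzuki \cite{CT} then treated all overconvergent $F$-isocrystals, using Kedlaya's semistable reduction theorem \cite{K11}. Without Frobenius structure, the best result we know of is a sufficient condition: after an alteration, the isocrystal has a logarithmic extension whose exponents generate a \emph{group} without Liouville numbers (\cite[2.3.13]{CT}, \cite{Sh10}, \cite{C18}; see \cite{C10} for curves). In that setting, stability under tensor products is recorded as open in \cite{C18}.

We give a necessary and sufficient condition. To an isocrystal $E$ we attach the set $\Exp(E)\subset\Z_p$ of the Christol--Mebkhout exponents of its regular restrictions to curves (see \ref{def-exp}). Our results are the following.
\begin{enumerate}
\item An overconvergent isocrystal $E$ on a smooth variety is overholonomic if and only if $\Exp(E)$ contains no Liouville number. A one-sided form of this condition characterizes overcoherence (Theorem \ref{main}).
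\item A complex with proper support, overcoherent after any base change, is overholonomic if and only if its dual is overcoherent. Thus $1$-overholonomicity already implies overholonomicity. Moreover, overholonomicity can be tested on curves (Theorem \ref{collapse}).
\item The conjecture on tensor products is false without Frobenius structure. Among the overholonomic complexes in (2), the external product with $\M$ preserves overholonomicity if and only if the exponents of $\M$ are rational (Theorem \ref{tensor}, Corollary \ref{counter}).
\end{enumerate}
The categories attached to varieties in \cite[\S4]{C09} consist of complexes with proper support. For isocrystals that are only partially overconvergent, we prove (1) when they become tame after an alteration. This covers the earlier results above, but we do not prove that it always happens.

When differences of exponents are Liouville, the logarithmic extension theorems on which \cite{CT} and \cite{C18} rest no longer apply. We therefore prove coherence and stability under duality by other means. The paper is arranged as follows.

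The first part collects the facts we use on arithmetic $\D$-modules. In the second, we study regular connections on families of annuli. Our tool is the system of projectors from Dwork's proof \cite{Dw} of the theorem of Christol and Mebkhout \cite{CM}. Exponents in families were studied before by Shiho \cite{Sh11} and Wang \cite{W}. The splitting in \ref{unip} is a variant of the generalized Fuchs theorem of \cite{KS,W}.

The third part concerns tame isocrystals. Its deep input is Kedlaya's theorem \cite[3.1.3]{K25} that an overconvergent isocrystal becomes regular on a generically finite cover.

In the fourth part we prove a coherence criterion. We show that the $\D$-module of a tame isocrystal is presented by its sections on one strict neighbourhood. We then conclude by a compactness argument in the manner of Cartan--Serre and Kiehl.

In the fifth part we control the dual of this $\D$-module through its quotients supported on the boundary. Results (1) and (2) follow in the sixth part, where the descent and the induction on $r$ are those of \cite[\S7]{C09} and \cite{CT}. The last part deals with tensor products.

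\section*{Notations}

Let $\V$ be a complete discrete valuation ring of mixed characteristic, with perfect residue field $k$ and fraction field $K$. We normalize $|p|=p^{-1}$. A base change is an extension $\V\to\V'$ of such rings. Formal schemes are smooth, separated and of finite type over $\V$, and roman letters denote their special fibres. We abbreviate $\D^\dag_{\PP,\Q}$ to $\D$ and $\D^\dag_\PP(\hdag T)_\Q$ to $\D(\hdag T)$. Without qualification, ``coherent'' means $\D$-coherent. Radii are taken in $p^\Q$, and $C$ denotes constants.

A number $\alpha\in\Z_p$ is \emph{of type $1$} if $v_p(\alpha-l)=o(l)$ as the integer $l$ tends to $+\infty$. It is \emph{non-Liouville} if $\alpha$ and $-\alpha$ are of type $1$. Algebraic numbers are non-Liouville.

\section{Recollections on arithmetic $\D$-modules}

\begin{vide}[Overcoherence and overholonomicity]\label{rec-oh}
A coherent complex $\M$ on $\PP$ is \emph{overcoherent}, or $0$-overholonomic, if $(\hdag T)f^!\M$ is coherent for every smooth $f\colon\PP'\to\PP$ and every divisor $T$ of $P'$. It is $(r+1)$-overholonomic if $\M$ and all the $\DD(\hdag T)f^!\M$ are $r$-overholonomic. It is \emph{overholonomic} if it is $r$-overholonomic for all $r$.

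For each $r$, this property is local. It is preserved by cones, direct factors, extraordinary inverse images, the functors $\RG_Z$ and $(\hdag Z)$, and proper direct images \cite[\S3]{C09}. A complex is overcoherent if and only if its cohomology modules are.
\end{vide}

\begin{vide}[Coherent and holonomic modules]\label{rec-coh}
We use freely the following results of Berthelot and Virrion (see \cite{Be96} and \cite[\S1]{C09}). The functor $(\hdag T)$ is exact on coherent modules, and $(\hdag T)\DD\simeq\DD_T(\hdag T)$. A coherent $\D(\hdag T)$-module which vanishes outside $T$ is zero. On an affine formal scheme, global sections are exact and fully faithful on coherent $\D(\hdag T)$-modules. Kashiwara's theorem, biduality and relative duality hold for coherent $\D(\hdag T)$-modules.

Suppose that a coherent $\D(\hdag T)$-module $\E$ is also $\D$-coherent. Then $(\hdag T_1)\E=\E$ for $T_1\subset T$, and the operations may be computed with either structure \cite[\S3.5]{C16b}.

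For a coherent module $\G$ we have $\HH^i\DD\G=0$ for $i>0$. One calls $\G$ \emph{holonomic} if this also holds for $i<0$. The module $\HH^0\DD\G$ is always holonomic. Holonomic modules are stable under $\DD$, extensions and coherent subquotients \cite{C11b}.
\end{vide}

\begin{vide}[Isocrystals]\label{rec-isoc}
A \emph{frame} $(\PP,T,X)$ consists of a formal scheme $\PP$, a divisor $T$ of $P$ and a reduced closed subscheme $X$ of $P$ such that $Y=X\setminus T$ is smooth. Caro constructs a fully faithful functor $\sp_+$ from $\mathrm{Isoc}^\dag(Y,X/K)$ to coherent $\D(\hdag T)$-modules supported in $X$. We call $E$ overcoherent or overholonomic if $\sp_+E$ is so as a $\D$-module. We need the following properties (\cite[\S\S3.1, 4.2 and 5.3.1]{C11a}, \cite{C15}, \cite[\S1]{C09}).
\begin{enumerate}
\item We have $\DD_T\sp_+E\simeq\sp_+E^\vee$. Up to shifts, $\sp_+$ commutes with tensor products and turns the inverse image by a morphism of frames $f$ into $\RG_{X'}(\hdag T')f^!$.
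\item If $X=P$, then $\sp_+=\sp_*$. Its essential image consists of the coherent $\D(\hdag T)$-modules which are $\O_{\PP,\Q}$-coherent outside $T$. This image is stable under coherent $\D(\hdag T)$-subquotients. If $X$ is smooth and $u\colon\X\to\PP$ lifts the inclusion, then $\sp_+=u_+\sp_*$.
\item Let $X$ be integral, and let $a\colon X'\to X$ be a projective, generically \'etale alteration with $X'$ smooth. Embed $X'$ in a projective space $f\colon\PP'\to\PP$. Then $\sp_+E$ is a direct factor of $f_+\sp_+(a^*E)$.
\end{enumerate}
One may always treat the connected components of $Y$ separately and replace $X$ by their closures.
\end{vide}

\begin{vide}[D\'evissage]\label{rec-dev}
An overcoherent complex $\M$ with support $X_0$ is \emph{devissable} if there are divisors $T_0,\dots,T_{q-1}$ with the following properties. Put $X_{i+1}=X_i\cap T_i$. Then $X_q=\emptyset$, each $(\PP,T_i,X_i)$ is a frame, and the cohomology modules of $(\hdag T_i)\RG_{X_i}\M$ have the form $\sp_+E$. We fix such a d\'evissage and call these isocrystals $E$ the \emph{constituents} of $\M$.

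A complex which is overcoherent after any base change, in the sense of \cite{C16a}, is devissable (\cite[6.2.3]{C11a}; see also \cite{C16a} and \cite[\S1.3]{C18}).
\end{vide}

\begin{vide}[Baire's argument]\label{baire}
Suppose that a Banach space $B$ is the union of the images of countably many bounded maps $B_s\to B$ of Banach spaces. By Baire's theorem and the open mapping theorem, one of these maps is surjective, and every $x\in B$ has a preimage under it of norm at most $C|x|$.

We apply this to fibre products. If, for each $x\in B$, a linear equation with bounded coefficients has a solution in one of countably many Banach spaces, then it has solutions of norm at most $C|x|$ in a single one of them.
\end{vide}

\section{Regular connections on relative annuli}

\begin{vide}[Setting]\label{setting}
Let $W$ be a smooth $K$-affinoid with its spectral norm, or the spectrum of a complete extension of $K$ (the \emph{field case}). Let $M$ be a vector bundle of rank $n$ on $W\times\{a_0<|t|<1\}$ with a connection relative to $W$. We assume that $M$ is a direct factor of a free module. We thus have finitely many sections $v_i$ of $M$ and $v_i^\vee$ of $M^\vee$ with $x=\sum_i\langle x,v_i^\vee\rangle v_i$ for all $x$.

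For an interval $I$, let $M_I$ be the module of sections over $|t|\in I$. Put
\[
\Big|\sum c_lt^l\Big|_\rho=\sup_l|c_l|\rho^l,\qquad |x|_\rho=\max_i|\langle x,v_i^\vee\rangle|_\rho,\qquad |x|_I=\sup_{\rho\in I}|x|_\rho .
\]
The \emph{Laurent coefficients} of $x$ are those of the functions $\langle x,v_i^\vee\rangle$. The \emph{polar part} of $x$ is obtained by keeping only the negative powers of $t$ in these functions.

Put $\theta=t\,\partial/\partial t$. We assume that $M$ is \emph{regular}, that is, $|\binom\theta Nv_i|_\rho\le p^{o(N)}$ for all $i$ and $\rho$. This is the Robba condition on the fibres over the finitely many Shilov points of $W$. It passes to duals, tensor products and subquotients.
\end{vide}

\begin{vide}[Functional calculus]\label{calc}
The Dwork--Robba theorem \cite[IV.3]{DGS}, applied at the Shilov points, bounds the operator norm of $\binom\theta N$ for $|\cdot|_\rho$ by $C_\rho(N+1)^{n-1}$.

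Let $\varphi$ be a function on $\Z_p$ which is analytic on each class modulo $p^m$. Let $\|\varphi\|_m$ be the maximum over $z\in\Z_p$ of the Gauss norms of the series $y\mapsto\varphi(z+p^my)$. By Amice's theorem \cite{Am}, the polynomials $\lfloor N/p^m\rfloor!\binom zN$ form an orthonormal basis for this norm. The Mahler expansion therefore defines an $\O(W)$-linear operator $\varphi(\theta)$ on each $M_I$, with
\begin{equation}\label{bound}
|\varphi(\theta)x|_\rho\le C_\rho\,p^{m(n-1)}\|\varphi\|_m\,|x|_\rho .
\end{equation}
By density of polynomials, $\varphi\mapsto\varphi(\theta)$ is multiplicative and $\varphi(\theta)t^l=t^l\varphi(\theta+l)$. Also, $\varphi(\theta)$ commutes with every bounded operator that commutes with $\theta$.

Let $e_{m,z}$ be the projector given by the characteristic function of $z+p^m\Z_p$. Let $h_m$ be the operator given by the function equal to $1/z$ outside $p^m\Z_p$ and to $0$ on $p^m\Z_p$. Then
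\begin{equation}\label{hm}
\theta h_m=1-e_{m,0},\qquad |h_m|_\rho\le C_\rho p^{mn},\qquad |\theta^Ne_{m,0}|_\rho\le C_\rho p^{m(n-1-N)} .
\end{equation}
For $\zeta^{p^m}=1$, the operator $\zeta^\theta$ is the Taylor isomorphism of $t\mapsto\zeta t$. It is therefore compatible with duals and tensor products. The image of $e_{m,z}$ is the subspace on which each $\zeta^\theta$ acts by $\zeta^z$.
\end{vide}

\begin{vide}[Exponents]\label{expo}
In the field case, an \emph{exponent} of $M$ is a tuple $\alpha\in\Z_p^n$ with the following property. For every closed interval $J$ there are a constant $C$ and, for all large $m$, sections $s_{m,j}\in e_{m,\alpha_j}M_J$ such that
\[
|s_{m,j}|_J\le p^{Cm},\qquad |s_{m,1}\wedge\dots\wedge s_{m,n}|_\rho\ge p^{-Cm}\quad(\rho\in J).
\]
We refer to \cite[\S13.5]{K22} and \cite[\S1.2]{K25}. Any two exponents $\alpha,\beta$ are weakly equivalent: for each $m$, after a permutation depending on $m$, the differences $\alpha_j-\beta_j$ are congruent modulo $p^m$ to integers of size at most $Cm$.

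In a short exact sequence, concatenating exponents of the outer terms gives an exponent of the middle term. By the definition, a tensor product has the exponent $(\alpha_i+\beta_j)_{i,j}$, and the inverse image of $M$ by $t\mapsto t^q$ has the exponent $q\alpha$ for every $q\ge1$.

We recall Dwork's construction, for arbitrary $W$. Let $w$ be a point of $W$. Choose $x_1,\dots,x_n$ among the $v_i$ and a Laurent coefficient $\ell\colon\bigwedge^nM\to\O(W)$ such that $\ell(x_1\wedge\dots\wedge x_n)(w)\ne0$. The projector $e_{m,z}$ is the sum of the $e_{m+1,z'}$ over the classes $z'$ lifting $z$. We can thus choose the $\alpha_j$ digit by digit so that
\[
|\ell(e_{m,\alpha_1}x_1\wedge\dots\wedge e_{m,\alpha_n}x_n)(w)|
\]
is nondecreasing in $m$. By \eqref{bound}, $\alpha$ is an exponent of the fibre at $w$. It is also an exponent at every point $w'$ such that $|g(w)|\le|g(w')|$ for all $g\in\O(W)$.
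\end{vide}

\begin{lemm}\label{inv}
In the field case, if one exponent has all its entries of type $1$ (resp.\ non-Liouville), then so does every exponent.
\end{lemm}

\begin{proof}
Let $\alpha,\beta$ be exponents, and suppose that $\beta_j$ is not of type $1$. For every large $L$ there are infinitely many $l>0$ with $\beta_j\equiv l\bmod p^m$, where $m=\lfloor l/L\rfloor$. Take $L\ge2C$. Weak equivalence gives $\alpha_i\equiv l'\bmod p^m$ for some $i$ and some $l'\in[l/2,3l/2]$. So some $\alpha_i$ is not of type $1$. The same argument applies to $-\alpha$ and $-\beta$.
\end{proof}

\begin{lemm}\label{local}
In the field case, let $\alpha$ be an exponent of $M$. Then $-\alpha$ is an exponent of $M^\vee$. Moreover, for each $\rho$ there are $C$ and $\eta<1$ such that, for all large $m$ and all $z$,
\[
|e_{m,z}v_i|_\rho\le p^{Cm}\eta^{d_m(z)},\qquad d_m(z):=\min\{|l|_\infty:\ l\in\Z,\ z\equiv\alpha_j+l\bmod p^m\text{ for some }j\}.
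\]
\end{lemm}

\begin{proof}
Choose closed intervals $J'$ and $J$ with $\rho$ interior to $J'$ and $J'$ interior to $J$. Let $\Delta_m$ be the determinant of the $s_{m,j}$ in a basis of $M_J$. The logarithm of its Gauss norm is convex in the logarithm of the radius, and is $O(m)$ on $J$. Hence $\Delta_m$ has $O(m)$ zeros over $J'$.

The set of these zeros is stable under $\mu_{p^m}$, because $s_{m,1}\wedge\dots\wedge s_{m,n}$ is an eigenvector of the $\zeta^\theta$. It is therefore empty for large $m$. So the $s_{m,j}$ form a basis of $M_{J'}$ whose dual basis has norm $p^{O(m)}$. The dual bases show that $-\alpha$ is an exponent of $M^\vee$.

Write $e_{m,z}v_i=\sum_jg_js_{m,j}$. Then $|g_j|_{J'}\le p^{O(m)}$ and $g_j(\zeta t)=\zeta^{z-\alpha_j}g_j(t)$. Only monomials $t^l$ with $|l|_\infty\ge d_m(z)$ can thus occur in $g_j$. Since $\rho$ is interior to $J'$, the estimate follows.
\end{proof}

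\begin{defi}\label{cond}
Let $f_m$ be the characteristic function of $p^m\Z_p^\times$. For arbitrary $W$, consider the following two conditions.
\begin{enumerate}
\item[(A)] There are integers $m(l)=o(l)$ such that, for all $i$ and $\rho$,
\[
\limsup_{l\to+\infty}|e_{m(l),l}v_i|_\rho^{1/l}<1,\qquad \limsup_{l\to+\infty}|e_{m(l),-l}v_i^\vee|_\rho^{1/l}<1 .
\]
\item[(B)] There are numbers $\omega(m)$ with $\omega(m)/m\to\infty$ such that, for all $i$ and $\rho$,
\[
\lim_{m\to\infty}\ \max_{|l|_\infty\le\omega(m)}|f_m(\theta+l)v_i|_\rho^{1/m}=0 .
\]
\end{enumerate}
\end{defi}

\begin{lemm}\label{fieldAB}
In the field case, let $S\subset\Z_p$ be a finite set containing the entries of an exponent. If the elements of $S$ are of type $1$, then (A) holds. If they are non-Liouville, then (B) holds too. The sequences $m(l)$ and $\omega(m)$ depend only on $S$.
\end{lemm}

\begin{proof}
For large $l$, put
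\[
m(l)=\lceil\sqrt l\,\rceil+\max\{v_p(\alpha-l'):\ \alpha\in S,\ l/2\le l'\le3l/2\}.
\]
Then $m(l)=o(l)$ and $d_{m(l)}(l)\ge l/2$. Lemma \ref{local} for $M$ and $M^\vee$ gives (A).

Let $2\omega(m)$ be the least size of an integer $l$ such that $v_p(\alpha+l)=m$ for some $\alpha\in S$. A given $l$ occurs for only finitely many $m$, so $\omega(m)\to\infty$. The non-Liouville hypothesis then gives $\omega(m)/m\to\infty$. Now $f_m(\theta+l)$ is the sum of the $e_{m+1,z}$ with $v_p(z+l)=m$. If $|l|_\infty\le\omega(m)$, these $z$ satisfy $d_{m+1}(z)\ge\omega(m)$. Lemma \ref{local} gives (B).
\end{proof}

\begin{prop}\label{bij}
Assume (A). For $a_0<a<a'<b<1$, the operator $\theta$ is bijective on $M_{(a',b)}/M_{(a,b)}$.
\end{prop}

\begin{proof}
Choose $\eta<1$ such that the sequences in (A) are $O(\eta^l)$ on $[a,b]$. By subdividing $[a,a']$, we may assume $\eta a'\le a$.

For surjectivity, it is enough to treat $x=\sum_{l>0}c_lt^{-l}v_i$ with $\limsup|c_l|^{1/l}\le a'$. By \eqref{hm},
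\[
x=\theta\Big(\sum_lc_lh_{m(l)}(t^{-l}v_i)\Big)+\sum_lc_lt^{-l}e_{m(l),l}v_i .
\]
The first series converges in $M_{(a',b)}$ because $m(l)=o(l)$. The second converges in $M_{(a,b)}$ because $\eta a'\le a$.

For injectivity, let $x\in M_{(a',b)}$ with $y=\theta x\in M_{(a,b)}$. The coefficient $c_l$ of $t^{-l}$ in $\langle x,v_i^\vee\rangle$ is the constant term of $\langle x,t^lv_i^\vee\rangle$. The constant term of $\theta g$ vanishes for every function $g$. So $c_l$ is also the constant term of
\[
-\langle y,h_{m(l)}(t^lv_i^\vee)\rangle+\langle x,t^le_{m(l),-l}v_i^\vee\rangle .
\]
Estimate the first term on a circle of radius close to $a$, and the second on a circle of radius close to $a'$. This gives $\limsup|c_l|^{1/l}\le\max(a,\eta a')=a$. Hence $x\in M_{(a,b)}$.
\end{proof}

\begin{prop}\label{conv}
In the field case, suppose that $\theta$ is surjective on $\bigcup_{a'<1}M_{(a',1)}/M_{(a,1)}$ for some $a\in(a_0,1)$. Then the entries of the exponents of $M$ are of type $1$.
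\end{prop}

\begin{proof}
By \ref{inv}, it suffices to treat an entry $\alpha=\alpha_j$ of the exponent given by Dwork's construction. Put $u_m=e_{m,\alpha}x_j$ and fix $a<\rho_0<\rho_1<1$. We have $|u_m|_\rho\le C_\rho p^{mn}$ for every $\rho$, and $|u_m|_{\rho_1}\ge p^{-O(m)}$. So there is a constant $C_1$ such that, for large $m$, $u_m$ has a Laurent coefficient of absolute value at least $p^{-C_1m}$ in a degree $l_m$ with $|l_m|_\infty\le C_1m$.

Fix $N$. The operator $\theta^N$ is surjective on the quotient in the statement. Apply \ref{baire} to the Banach space of polar parts converging for $|t|\ge\rho_1$. We obtain $\rho\in(\rho_1,1)$ and $C_N$ such that every $x\in M_{(a_0,1)}$ can be written, on the circle of radius $\rho$, as
\[
x=\theta^Ny+y',\qquad y\in M_{[\rho,\rho]},\quad y'\in M_{[\rho_0,\rho]},\qquad |y|_\rho,\ |y'|_{[\rho_0,\rho]}\le C_N|x|_{[\rho_1,\rho]} .
\]
Here the non-polar part of $x$ is put into $y'$.

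Suppose that $\alpha$ is not of type $1$. For every large $L>C_1$ there are infinitely many $l$ with $\alpha\equiv l\bmod p^m$, where $m=\lfloor l/L\rfloor$. Take $x=t^{-l}u_m$. Then
\[
x=e_{m,0}x=\theta^Ne_{m,0}y+e_{m,0}y'.
\]
Compare the Laurent coefficients in the negative degree $l_m-l$. By \eqref{bound} and \eqref{hm},
\[
p^{-C_1m}\le C'_N\,p^{2mn}\rho_1^{-l}\max\big(p^{-mN},\rho_0^{\,l-C_1m}\big).
\]
Taking $m$-th roots and letting $l$ grow, we find
\[
p^{-C_1-2n}\le\max\big(p^{-N}\rho_1^{-L},\ \rho_0^{-C_1}(\rho_0/\rho_1)^L\big).
\]
This is false if we choose first $L$ and then $N$ large enough.
\end{proof}

\begin{prop}\label{unip}
Assume (B), and let $H$ be the kernel of $\theta^n$ on $M_{(a_0,1)}$. Let $I'$ and $I$ be closed intervals of positive length, with $I'$ interior to $I$.
\begin{enumerate}
\item There is a bounded $\O(W)$-linear projector $e\colon M_I\to H$ such that $x-ex\in\theta M_{I'}$ for all $x\in M_I$.
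\item The $\O(W)$-module $H$ is finite projective, and its formation commutes with restriction to affinoid subdomains of $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $x\in M_I$ as $\sum c_{il}t^lv_i$. There is $\eta<1$ with $|c_{il}t^l|_{I'}\le\eta^{|l|_\infty}|x|_I$. Use (B) for $|l|_\infty\le\omega(m)$ and \eqref{bound} for the other $l$. We see that the norm of $f_m(\theta)\colon M_I\to M_{I'}$ decreases faster than any geometric sequence. Therefore
\[
e=\lim_me_{m,0}=1-\sum_{m\ge0}f_m(\theta),\qquad h=\sum_{m\ge0}h_{m+1}f_m(\theta)
\]
are bounded maps $M_I\to M_{I'}$, and $\theta h=1-e$. By \eqref{hm} we have $\theta^ne=0$. Since $1-e_{m,0}=h_m^n\theta^n$, the map $e$ is the identity on $H$.

On the fibre over a Shilov point of $W$, the kernel of $\theta^n$ is finite dimensional. So the norms $|\cdot|_\rho$ are all equivalent on $H$, and $H$ is complete for each of them. As $M_{(a_0,1)}$ is dense in $M_I$, the map $e$ sends $M_I$ boundedly onto $H$. This proves (1).

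The identity of $H$ factors through the restriction $M_I\to M_{I'}$. By truncating Laurent series, this restriction is a limit in norm of maps which factor through finite free $\O(W)$-modules. Hence some automorphism of $H$ factors through a finite free module, and $H$ is finite projective. The last assertion holds because $M_I$ and $e$ commute with completed extension of scalars.
\end{proof}

\section{Tame isocrystals and their exponents}

\begin{vide}[Charts]\label{chart}
A \emph{chart} is an affine formal scheme $\X$ with \'etale coordinates $t_1,\dots,t_d$. We put $\ZZ_j=V(t_j)$, which may be empty, $Z=\bigcup_jZ_j$ and $\theta_j=t_j\partial_j$. Every smooth variety with a strict normal crossing divisor is locally the special fibre of a chart.

For $J\subset\{1,\dots,d\}$, let $u_J\colon\ZZ_J=\bigcap_{j\in J}\ZZ_j\to\X$ be the inclusion. Put $T_J=\bigcup_{j\notin J}Z_j$ and $\ZZ_J^\circ=\ZZ_J\setminus T_J$. Then $\ZZ_J$ is a chart. The coordinates identify the tube of $Z_J$ with the product of $\ZZ_{J,K}$ and an open unit polydisc.

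For $\lambda\in(0,1]^d$, let $V_\lambda\subset\X_K$ be the affinoid defined by $|t_j|\ge\lambda_j$ for all $j$, with spectral norm $|\cdot|_\lambda$. A scalar $\lambda$ stands for the constant tuple. For a function $g$, the number $\log|g|_\lambda$ is a convex function of $\log\lambda$. Indeed, suppose first that all $\lambda_j<1$, and expand $g=\sum c_lt_J^l$ on the tube of $Z_J^\circ$. The supremum of $|g|$ on this part of $V_\lambda$ is $\sup_l|c_l|\prod_{j\in J}\max(1,\lambda_j^{l_j})$. We take the maximum over $J$, and pass to the limit if some $\lambda_j=1$.

The same description gives, for $\lambda=(\rho,1,\dots,1)$,
\begin{equation}\label{axis}
|g|_\lambda=\max(|g|_{1},\ |g|_{Z_1,\rho}),
\end{equation}
where the last term is the Gauss norm on $\ZZ^\circ_{1,K}\times\{|t_1|=\rho\}$.

An \emph{isocrystal on the chart} is an object $E$ of $\mathrm{Isoc}^\dag(X\setminus Z,X/K)$. It comes from a projective module with integrable connection on some $V_{a_0}$ with $a_0<1$. We fix $v_i,v_i^\vee$ there as in \ref{setting}, and obtain Banach modules $E_\lambda=\Gamma(V_\lambda,E)$. Overconvergence means that, for every $\eta<1$, the operators $\partial^{[\mathbf i]}$ have norm $O(\eta^{-|\mathbf i|})$ on $E_\lambda$ when $\lambda$ is close to $1$.

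Let $W_\lambda\subset\ZZ_{1,K}$ be defined by $|t_j|\ge\lambda_j$ for $j\ge2$. We write $M(\lambda)$ for the restriction of $E$ to $W_\lambda\times\{a_0<|t_1|<1\}$. Everything said for $Z_1$ applies to each $Z_j$.

Suppose that $\lambda\le\lambda'$ differ only in the first coordinate, and let $\lambda_1'\le\mu<1$. Tate's acyclicity theorem gives an exact sequence
\begin{equation}\label{tate}
0\to E_\lambda\to E_{\lambda'}\oplus M(\lambda)_{[\lambda_1,\mu]}\to M(\lambda)_{[\lambda'_1,\mu]}\to0 .
\end{equation}
\end{vide}

\begin{defi}
An isocrystal $E$ on a chart is \emph{regular along $Z$} if, for $a_0$ close to $1$, its restriction to the annulus over the Gauss point of each component of each $Z_j$ is regular. It is \emph{tame} if, for some $a_0<1$, we have $|\binom{\theta_j}Nv_i|_{a_0}\le p^{o(N)}$ for all $i$ and $j$.

For a tame isocrystal we always fix such an $a_0$. All the $M(\lambda)$ with $\lambda\ge a_0$ are then regular.
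\end{defi}

\begin{lemm}\label{tame}
An isocrystal on a chart is tame if and only if it is regular along $Z$. Tameness is preserved by inverse image under any morphism $g\colon X'\to X$ of special fibres of charts such that $g^{-1}(Z)\subset Z'$.
\end{lemm}

\begin{proof}
A tame isocrystal is clearly regular along $Z$. Conversely, let $M$ be the regular connection on the annulus over the completed function field of a component of $Z_1$. For $j\ne1$, let $\phi(r)\ge0$ be minus the logarithm of the intrinsic radius of $\partial_j$ on $M$ at $|t_1|=e^{-r}$. By overconvergence, $\phi(r)\to0$ as $r\to0$.

By \cite[Theorem 2.2.6]{KX}, $\phi$ is continuous and piecewise affine. Moreover, where $\phi>c>0$, its slopes lie in $(n!\,p^s)^{-1}\Z$, with $s$ depending only on $c$.

Now $e_{m,0}M$ is a module of rank $n$ on the annulus with coordinate $t_1^{p^m}$. It is stable under $\partial_j$, and $M=\bigoplus_{0\le l<p^m}t_1^le_{m,0}M$. The function attached to $e_{m,0}M$ is thus $r\mapsto\phi(r/p^m)$. So, where $\phi>c$, the slopes of $\phi$ lie in $p^m(n!\,p^s)^{-1}\Z$ for every $m$, and they vanish. It follows that $\phi=0$.

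By \eqref{axis}, the bound $|\binom{\theta_j}Nv_i|_\lambda\le p^{o(N)}$ now holds for all $j$ when $\lambda$ has one coordinate $\rho$ close to $1$ and the others equal to $1$. By convexity it holds for $\lambda=\rho^{1/d}$. Thus $E$ is tame.

For the second assertion, each $g^*t_j$ is locally a unit times a monomial. Lift these expressions; this lifts $g$. By Taylor's formula, a tame $E$ is constant on the polydisc $|t_j-t_j(w)|<|t_j(w)|$ around any point $w$ of $V_{a_0}$ with values in a complete extension of $K$. The lift of $g$ maps the generic discs along $Z'$ of radius close to $1$ into such polydiscs. Hence $g^*E$ is regular along $Z'$.
\end{proof}

\begin{defi}
An isocrystal $E$ on a frame is \emph{potentially tame} if the closure of each component of $Y$ has a projective, generically \'etale alteration $X'$ with the following properties: $X'$ is smooth, the inverse image of $T$ is a strict normal crossing divisor, and the inverse image of $E$ is tame on charts covering $X'$.
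\end{defi}

\begin{prop}\label{pot}
If $X$ is proper, or if $E$ has a Frobenius structure, then $E$ is potentially tame. Potential tameness is preserved by morphisms of frames for which $Y_1\to Y$ is smooth.
\end{prop}

\begin{proof}
With a Frobenius structure, this follows from \cite[2.4.4]{K11} and \ref{tame}.

Let $X$ be proper and integral. Kedlaya's theorem \cite[Theorem 3.1.3]{K25} provides a dominant, generically finite morphism $Y_1\to Y$ with the following property. Let $X_2$ be smooth, let $Z_2\subset X_2$ be a strict normal crossing divisor, and let $X_2\setminus Z_2\to Y_1$ be dominant. Then the inverse image of $E$ is regular along $Z_2$.

We may take $Y_1$ integral. By \cite{dJ}, choose an alteration $X'$ of the required shape whose function field contains the separable closure of $k(Y)$ in $k(Y_1)$. Then $k(Y_1)\subset k(X')^{1/q}$ for some power $q$ of $p$.

On a chart of $X'$, extract $q$-th roots of the coordinates. The new chart has function field $k(X')^{1/q}$, so $E$ becomes regular along its boundary. Thus each connection of $E$ on a generic annulus of $X'$ becomes regular after extension of scalars and inverse image by $t\mapsto t^q$. Its intrinsic radius tends to $1$ at the boundary. By the uniqueness of Frobenius antecedents and the formula for their radius \cite[10.4.2]{K22}, it is already regular near the boundary. We conclude by \ref{tame}.

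For the last assertion, apply \cite{dJ} to dominant components of $X_1\times_XX'$ and use \ref{tame}.
\end{proof}

\begin{defi}\label{def-exp}
Let $E\in\mathrm{Isoc}^\dag(Y,X/K)$. A \emph{test curve} is a chart $\mathfrak C$ of dimension $1$, whose coordinate $s$ has a single zero $c$, together with a morphism $\gamma\colon C\to X$ sending $C\setminus\{c\}$ into $Y$. The isocrystal $\gamma^*E$ gives a connection on an annulus $a_0<|s|<1$. We define $\Exp(E)\subset\Z_p$ as the set of entries of the exponents of these connections, over all test curves for which the connection is regular for $a_0$ close to $1$.
\end{defi}

The set $\Exp$ can only decrease under inverse image. By \ref{local} we have $\Exp(E^\vee)=-\Exp(E)$. Extracting roots of $s$ shows that $\Exp(E)$ is stable under multiplication by positive integers.

We call an isocrystal on a chart \emph{admissible} if it is tame and $\Exp(E)$ contains no Liouville number. A tame isocrystal is regular along every test curve, by \ref{tame}. By \ref{expo} and \ref{inv}, admissibility therefore passes to duals and subquotients, and a tame extension of admissible isocrystals is admissible.

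\begin{prop}\label{AB}
Let $E$ be a tame isocrystal on a chart.
\begin{enumerate}
\item If $\Exp(E)$ consists of numbers of type $1$, then $M(\lambda)$ satisfies (A) for all $\lambda\in(a_0,1]^d$. If $E$ is admissible, $M(\lambda)$ also satisfies (B).
\item After any base change, the connection of $E$ along every test curve has an exponent with entries in $\Exp(E)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On each component of $Z_1^\circ$, choose a closed point and an unramified lift $w$ of it. The fibre of $M(1)$ at $w$ belongs to the test curve defined by $t_j=t_j(w)$ for $j\ge2$. By Dwork's construction, the fibre at the Gauss point of the component has an exponent in common with the fibre at $w$. Its entries lie in $\Exp(E)$.

These Gauss points form the Shilov boundary of $W_1$, so \ref{fieldAB} gives the conditions for $\lambda=1$. In general, choose $\varepsilon>0$ with $\lambda^{1+\varepsilon}\ge a_0$. On $W_{\lambda^{1+\varepsilon}}$, \eqref{bound} bounds the sequences in (A) by $p^{o(l)}$ and those in (B) by $p^{O(m)}$. Convexity between $1$ and $\lambda^{1+\varepsilon}$ gives (A) and (B) at $\lambda$.

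(2) Let $k'$ be the new residue field. After a finite extension, the point $c$ is rational. Spread the test curve out to a family $\mathcal C\to S$, where $S$ is a smooth integral $k$-variety and $\mathrm{Spec}\,k'\to S$ is dominant. After shrinking, $\mathcal C$ is the special fibre of a chart with boundary $\{s=0\}\simeq S$, and it maps to $X$.

The inverse image of $E$ on this chart is tame. As in (1), its fibre at the Gauss point of $S$ has an exponent with entries in $\Exp(E)$. The connection on the given test curve is a scalar extension of this fibre.
\end{proof}

\begin{prop}\label{near}
Let $E$ be admissible. The modules $H(\lambda)$ attached to the $M(\lambda)$ by \ref{unip} form an admissible isocrystal $H$ on the chart $\ZZ_1$.
\end{prop}

\begin{proof}
The $\partial_j$ with $j\ge2$ commute with $\theta_1$, so they define an integrable connection on $H$. The bounds on the $\binom{\theta_j}N$ restrict from $E$ to $H$. They show that $H$ is overconvergent and tame.

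Let $H^0\subset H$ be the kernel of $\theta_1$. The graded pieces of the filtration of $H$ by the kernels of the powers of $\theta_1$ embed in $H^0$. So it suffices to show that $H^0$ is admissible.

The module $H/H^0$ has a connection and is therefore projective. Hence $H^0(\lambda)$ is a direct factor of the $\O(W_\lambda)$-module $M(\lambda)_I$. It thus injects into the horizontal sections on each fibre. Writing $\pi$ for the projection to $W_\lambda$, we conclude that $\pi^*H^0$ is a horizontal subbundle of $M(\lambda)$.

Let $\gamma\colon C\to Z_1$ be a test curve for $H^0$. Form $C'=C\times_{\A^d}X$ using the map $(s,\gamma^*t_2,\dots,\gamma^*t_d)$, and shrink $C'$ around $(c,\gamma(c))$. We obtain a test curve $\gamma'\colon C'\to X$ with the same annulus, on which $\pi\circ\gamma'=\gamma$ for compatible lifts. So $\gamma^*H^0$ is a subconnection of $\gamma'^*E$ on this annulus, and its exponents are non-Liouville.
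\end{proof}

\section{A coherence criterion}

In this section $E$ is an isocrystal on a chart $\X$ and $\E=\sp_*E$. We put $E_\infty=\varinjlim_{\lambda<1}E_\lambda=\Gamma(\X,\E)$ and $R=\O(\X_K)$. For an affine open $\U$, let $D_m(\U)=\Gamma(\U,\widehat\D^{(m)}_{\X,\Q})$, and put $D_m=D_m(\X)$. These are noetherian Banach algebras, so their finitely generated modules are Banach spaces.

\begin{theo}\label{coh}
If $E$ is tame and $\Exp(E)$ consists of numbers of type $1$, then $\E$ is coherent.
\end{theo}

\begin{proof}
For a Banach $R$-module $N$ with a bounded integrable connection, put
\[
P(N)=\varinjlim_mD_m\widehat\otimes_RN=\Big\{\sum_{\mathbf i\in\N^d}\partial^{[\mathbf i]}\otimes x_{\mathbf i}:\ |x_{\mathbf i}|=O(\eta^{|\mathbf i|})\text{ for some }\eta<1\Big\}.
\]
The maps $\delta_j(L\otimes x)=L\partial_j\otimes x-L\otimes\partial_jx$ commute with one another and with the left action of $\Gamma(\X,\D)$. Put $Q(N)=P(N)/\sum_j\delta_jP(N)$.

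We extend $P$ and $Q$ to inductive sequences of Banach modules by taking limits. Bounded $K$-linear maps act on $P$ coefficient by coefficient. By \ref{baire}, $P$ turns a complex of inductive sequences whose limit is exact into an exact complex.

\smallskip
\emph{Step 1. The action map $Q(E_\infty)\to E_\infty$ is bijective.} It is clearly surjective. In one variable we have
\[
\partial^{[l]}\otimes x-1\otimes\partial^{[l]}x=\delta\Big(\sum_{i+j=l-1}\frac{i!\,j!}{l!}\,\partial^{[i]}\otimes\partial^{[j]}x\Big),\qquad \Big|\frac{i!\,j!}{l!}\Big|\le l .
\]
If the $x_l$ decay geometrically, overconvergence allows us to sum these identities in $P(E_\lambda)$ for $\lambda$ close to $1$. Treat the variables one after another. Every element of $P(E_\infty)$ is then congruent to $1\otimes y$, where $y$ is its image in $E_\infty$. This proves injectivity.

\smallskip
\emph{Step 2. For $\lambda\in(a_0,1)^d$, put $E^\dag_\lambda=\varinjlim_{\nu<\lambda}E_\nu$. Then $Q(E^\dag_\lambda)\to E_\infty$ is bijective.} By Step 1, it suffices to show that $Q(E_\lambda^\dag)\to Q(E_{\lambda'}^\dag)$ is bijective when $\lambda\le\lambda'$ differ in one coordinate, say the first. Fix $\mu\in(\lambda'_1,1)$. Passing to the limit in \eqref{tate} gives an exact sequence
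\[
0\to E_\lambda^\dag\to E_{\lambda'}^\dag\oplus N\to N'\to0 .
\]
Here $N$ and $N'$ are the limits of $M(\nu)_{(a,b)}$ and $M(\nu)_{(a',b)}$ as $\nu\uparrow\lambda$, $a\uparrow\lambda_1$, $a'\uparrow\lambda_1'$ and $b\downarrow\mu$. Closed intervals give the same limits.

By \ref{AB} and \ref{bij}, the map of two-term complexes $(N,\partial_1)\to(N',\partial_1)$ is a quasi-isomorphism, since $\partial_1=t_1^{-1}\theta_1$. It remains one after applying $P$, with $\partial_1$ acting on the coefficients.

On these annuli $|t_1|\le b<1$. So the formula
\[
\Phi(\partial^{[\mathbf i]}\otimes x)=\sum_{l\ge0}\partial^{[\mathbf i]}\partial_1^{[l]}\otimes t_1^lx
\]
defines compatible automorphisms of $P(N)$ and $P(N')$. The inverse is obtained by replacing $t_1$ by $-t_1$. A direct computation gives
\[
\delta_1\Phi(\partial^{[\mathbf i]}\otimes x)=-\Phi(\partial^{[\mathbf i]}\otimes\partial_1x).
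\]
Hence $(P(N),\delta_1)\to(P(N'),\delta_1)$ is a quasi-isomorphism. By the exact sequence, so is $(P(E_\lambda^\dag),\delta_1)\to(P(E^\dag_{\lambda'}),\delta_1)$. We conclude by taking the cokernel of $\delta_1$ and dividing by the other $\delta_j$.

\smallskip
\emph{Step 3. Compactness.} Fix scalars $a_0<\lambda<\lambda'<1$. By Step 2, $Q(E_\lambda)\to Q(E_\infty)$ is surjective. Apply \ref{baire} to $E_{\lambda'}$. We obtain $m$, $\lambda''\in[\lambda',1)$ and $C$ with the following property, where $F_\nu=D_m\widehat\otimes_RE_\nu$. Every $x\in F_{\lambda'}$ can be written in $F_{\lambda''}$ as
\[
x=y+\sum_j\delta_jz_j,\qquad y\in F_\lambda,\quad z_j\in F_{\lambda''},\qquad |y|,\ |z_j|\le C|x| .
\]
(We get this first for $x\in1\otimes E_{\lambda'}$. We then multiply on the left by the orthonormal basis $\partial^{\langle\mathbf i\rangle_{(m)}}$ of $D_m$.)

A function $g$ on $V_\lambda$ is a series $\sum_{\mathbf i}r_{\mathbf i}t^{-\mathbf i}$ with $r_{\mathbf i}\in R$ and $|r_{\mathbf i}|\le C'\lambda^{|\mathbf i|}|g|_\lambda$. Truncating such series, we find $w_1,\dots,w_q\in E_\lambda$ such that every $y\in F_\lambda$ can be written in $F_{\lambda'}$ as
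\[
y=\sum_lL_l\otimes w_l+x',\qquad L_l\in D_m,\qquad |L_l|\le C''|y|,\quad |x'|\le|y|/(2C).
\]
Alternate the two decompositions and sum the resulting series. For every $x\in E_{\lambda'}$ we get
\begin{equation}\label{gen}
1\otimes x\equiv\sum_lL_l\otimes w_l\pmod{\textstyle\sum_j\delta_jF_{\lambda''}},\qquad L_l\in D_m,\quad |L_l|\le C'''|x|_{\lambda'} .
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} Let $G$ be the $D_m$-submodule of $F_{\lambda''}/\sum_j\delta_jF_{\lambda''}$ generated by the $1\otimes w_l$. Give it the Banach topology of a finitely generated $D_m$-module. By \eqref{gen}, $x\mapsto1\otimes x$ is a bounded, $R$-linear, horizontal map $\iota\colon E_{\lambda'}\to G$.

The module $\G=\D\otimes_{D_m}G$ is coherent, and the action map $G\to E_\infty$ induces a morphism $\G\to\E$.

Let $\U\subset\X$ be an affine open. By continuity, $\iota$ extends to a horizontal map from $(E|_\U)_{\lambda'}=\O(\U_K)\widehat\otimes_RE_{\lambda'}$ to the Banach module $D_m(\U)\otimes_{D_m}G$. Extending linearly at each level $m'\ge m$, we obtain a $\Gamma(\U,\D)$-linear map
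\[
Q\big((E|_\U)^\dag_{\lambda'}\big)\longrightarrow\Gamma(\U,\G),
\]
compatible with restriction in $\U$. Its composite with $\Gamma(\U,\G)\to\Gamma(\U,\E)$ is the action map, by continuity. This composite is bijective, because Step 2 applies to $\U$ with the same $a_0$. Hence $\E$ is a direct factor of $\G$, and it is coherent.
\end{proof}

\begin{prop}\label{curve}
Suppose that $d=1$, that $Z$ is a single point, and that $E$ is regular along $Z$. If $\E$ is coherent, the entries of the exponents of $E$ along $Z$ are of type $1$.
\end{prop}

\begin{proof}
Choose $\lambda$ such that $E_\lambda$ contains generators of $E_\infty$ over $\Gamma(\X,\D)$. Since $\Gamma(\X,\D)=R+\partial\,\Gamma(\X,\D)$, we have $E_\infty=E_\lambda+\partial E_\infty$. Multiplying by $t$ gives $E_\infty=E_\lambda+\theta E_\infty$. By \eqref{tate}, $E_\infty/E_\lambda$ surjects onto $\bigcup_{a'}M_{(a',1)}/M_{(\lambda,1)}$. So \ref{conv} applies.
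\end{proof}

\section{Stability under duality}

In this section $E$ is an admissible isocrystal on a chart $\X$. The module $\E=\sp_*E$ is coherent by \ref{coh}.

\begin{lemm}\label{quot}
Let $T$ be a union of some of the $Z_j$ with $j\ge2$, and let $\FF$ be a coherent $\D(\hdag T\cap Z_1)$-module on $\ZZ_1$. If $u_{1+}\FF$ is a $\D(\hdag T)$-linear quotient of $\E$, then $\FF$ is a quotient of $\sp_*H$, with $H$ as in \ref{near}.
\end{lemm}

\begin{proof}
Let $F$ and $G$ be the global sections of $\FF$ and $u_{1+}\FF$, and let $\psi\colon E_\infty\to G$ be the given surjection. Let $D_m(T)$ be the noetherian Banach algebra of operators of level $m$ with singularities along $T$.

Choose generators $g_1,\dots,g_q$ of $F$. Let $F_m\subset F$ be the submodule which they generate at level $m$, and let $G_m\subset G$ be the one generated by the $1\otimes g_i$. These Banach spaces exhaust $F$ and $G$.

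The module $G_m$ is a quotient of $(D_m(T)/D_m(T)t_1)^q$. Its elements are the series $\sum_l\partial_1^{\langle l\rangle_{(m)}}\otimes y_l$ with $y_l\to0$ in $F_m$. Taking the term $y_0$ defines bounded maps $G_m\to F_m$. They give a surjection $\mathrm{pr}\colon G\to F$ which kills $\partial_1G$ and commutes with the other $\partial_j$.

The function $\partial_1^{\langle l\rangle_{(m)}}(t_1^{p^{m+1}})$ lies in the ideal $(t_1)$ unless $l=p^{m+1}$, in which case it equals $p!$. By Leibniz's rule, $t_1^{p^{m+1}}$ therefore acts on $G_m$ with norm at most $|p|$. So, for $\mu<1$ close to $1$, $G_m$ is a Banach module over the ring of functions on $\{|t_1|\le\mu\}\subset\X_K$. The functions pulled back from $\ZZ_{1,K}$ commute with $\partial_1$, and $\mathrm{pr}$ is linear over them.

By \eqref{gen}, for each $\lambda<1$ the map $\psi$ sends $E_\lambda$ boundedly into some $G_m$. Taking $\mu>\lambda$ as above, it extends uniquely to a bounded horizontal map
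\[
\psi\colon M(\lambda)_{[\lambda,\mu]}=E_\lambda\widehat\otimes_R\O(|t_1|\le\mu)\longrightarrow G_m .
\]
Put $\chi(x)=\mathrm{pr}\,\psi(t_1^{-1}x)$. This map is bounded and $\O(\ZZ_{1,K})$-linear. It commutes with the $\partial_j$ for $j\ge2$ and kills the image of $\theta_1$.

By density of $E_\lambda$, the maps $\chi$ are compatible as $\lambda$, $m$ and $\mu$ vary. Restricting them to the $H(\lambda)$ gives a map $\chi\colon\Gamma(\ZZ_1,\sp_*H)\to F$. By continuity it is linear over $\Gamma(\ZZ_1,\D(\hdag T\cap Z_1))$.

Every element of $F$ has the form $\chi(x)$ with $x\in E_\nu$ for some $\nu$. Take $\lambda>\nu$. By \ref{unip}, $x-ex$ lies in $\theta_1M(\lambda)_{[\lambda,\mu]}$, so $\chi(x)=\chi(ex)$ with $ex\in H(\lambda)$. Thus $\chi$ is surjective, and it gives the required surjection of coherent modules.
\end{proof}

\begin{defi}
Let $\T(\X)$ be the strictly full triangulated subcategory of $D^{\mathrm b}_{\mathrm{coh}}(\D)$ generated by the modules $u_{J+}\sp_*F$, where $J\subset\{1,\dots,d\}$ and $F$ is admissible on $\ZZ_J$.
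\end{defi}

\begin{theo}\label{dual}
\begin{enumerate}
\item Every coherent subquotient of a cohomology module of an object of $\T(\X)$ is holonomic and belongs to $\T(\X)$.
\item The category $\T(\X)$ is stable under $\DD$.
\end{enumerate}
\end{theo}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. It suffices to check both assertions on generators. For (1), this is because the modules whose coherent subquotients are all holonomic and in $\T(\X)$ are stable under extensions and coherent subquotients.

Let $\T'$ be the subcategory generated by the generators with $J\ne\emptyset$. By induction, Kashiwara's theorem and relative duality, (1) and (2) hold with $\T'$ in place of $\T(\X)$. It remains to treat the modules $\E$.

\smallskip
\emph{Step 1. A coherent quotient $\G$ of $\E$ supported in $Z$ belongs to $\T'$.} Let $\mathcal J$ be a family of nonempty subsets of $\{1,\dots,d\}$, closed under passing to larger subsets, such that $\G$ is supported in $\bigcup_{J\in\mathcal J}Z_J$. We use induction on the size of $\mathcal J$. Let $J\in\mathcal J$ be minimal.

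Every other $Z_{J'}$ with $J'\in\mathcal J$ lies in $T_J$. So $(\hdag T_J)\G=u_{J+}\FF$ for a coherent $\D(\hdag T_J\cap Z_J)$-module $\FF$. The module $u_{J+}\FF$ is a quotient of $(\hdag T_J)\E=\E$. Apply \ref{quot} and \ref{near} once for each index in $J$. We find that $\FF$ is a quotient of the module of an admissible isocrystal on $\ZZ_J$. By \ref{rec-isoc}(2), $\FF=\sp_*F$ with $F$ admissible.

Dualizing the morphism $\DD\G\to(\hdag T_J)\DD\G\simeq u_{J+}\sp_*F^\vee$ gives a morphism
\[
\DD(u_{J+}\sp_*F^\vee)\longrightarrow\G
\]
which is an isomorphism outside $T_J$. Its source is a module in $\T'$, so its image is in $\T'$. Its cokernel is a coherent quotient of $\E$ supported in $\bigcup_{J'\in\mathcal J\setminus\{J\}}Z_{J'}$, so it is in $\T'$ by induction. Hence $\G\in\T'$.

\smallskip
\emph{Step 2. Proof of (1).} The morphism $\DD\HH^0\DD\E\to\E$ has a holonomic source and is an isomorphism outside $Z$. Its cokernel is in $\T'$ by Step 1, and is thus holonomic. So $\E$ is holonomic.

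Let $\NN\subset\E$ be a coherent submodule. Then $\E_1=(\hdag Z)\NN\subset\E$ comes from a subisocrystal of $E$, which is admissible. By Step 1 for $\E_1$, the quotient $\E_1/\NN$ is in $\T'$. Hence $\NN\in\T(\X)$, and the same follows for coherent subquotients of $\E$.

\smallskip
\emph{Step 3. Proof of (2).} Consider the morphism of modules $\DD\E\to(\hdag Z)\DD\E\simeq\sp_*E^\vee$. Its image is in $\T(\X)$ by (1). Its kernel $\NN$ is holonomic and supported in $Z$. Therefore $\DD\NN$ is a quotient of $\E$ supported in $Z$. By Step 1 it lies in $\T'$, and so does $\NN$. Hence $\DD\E\in\T(\X)$.
\end{proof}

\section{Overholonomicity of isocrystals and of complexes}

\begin{theo}\label{main}
Let $(\PP,T,X)$ be a frame, $E\in\mathrm{Isoc}^\dag(Y,X/K)$ and $\E=\sp_+E$. Suppose that $X$ is proper or, more generally, that $E$ is potentially tame.
\begin{enumerate}
\item The following conditions are equivalent:
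\begin{enumerate}
\item $\E$ is overcoherent;
\item $\sp_*\gamma^*E$ is coherent for every test curve $\gamma$;
\item every element of $\Exp(E)$ is of type $1$.
\end{enumerate}
\item The following conditions are equivalent:
\begin{enumerate}
\item $\E$ is overholonomic;
\item $\E$ and $\DD\E$ are overcoherent;
\item $\Exp(E)$ contains no Liouville number.
\end{enumerate}
\item If $\E$ is overcoherent (resp.\ overholonomic), it remains so after any base change.
\end{enumerate}
\end{theo}

\begin{proof}
We may suppose $X$ integral. By \ref{pot}, choose an alteration $X'$ on which $E$ becomes a tame isocrystal $E'$, and put $\E'=\sp_+E'$. By \ref{rec-isoc}, $\E$ is a direct factor of $f_+\E'$ with $f\colon\PP'\to\PP$ proper. Locally on $\PP'$ we have $\E'=u_+\sp_*E'$, where $u\colon\X'\to\PP'$ is a closed immersion of a chart.

(1) Up to a shift, $\sp_*\gamma^*E$ is $(\hdag c)\gamma^!\E$, so (a) implies (b). By \ref{curve}, (b) implies (c).

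Assume (c). Since $\Exp(E')\subset\Exp(E)$, Theorem \ref{coh} shows that $\E'$ is coherent. Hence $\E$ is coherent. Now let $g\colon\PP_1\to\PP$ be smooth and let $T_1$ be a divisor of $P_1$. Then $(\hdag T_1)g^!\E$ is a shift of $\sp_+E_1$, where $E_1$ is the inverse image of $E$ on the frame $(\PP_1,T_1\cup g^{-1}T,g^{-1}X)$. The isocrystal $E_1$ is potentially tame and satisfies (c). So $\sp_+E_1$ is coherent by what we have just proved. This gives (a).

(2) That (a) implies (b) is clear. Under (b), the module $\sp_+E^\vee=(\hdag T)\DD\E$ is overcoherent. Applying (1) to $E$ and $E^\vee$ gives (c).

We now show, by induction on $r$ and for all frames at once, that $\sp_+E$ is $r$-overholonomic whenever $E$ is potentially tame and satisfies (c). The case $r=0$ is (1).

Assume the assertion for $r$. The generators of $\T(\X')$ are then $r$-overholonomic, and hence so are all its objects. By \ref{dual}, this applies to $\DD\sp_*E'$. By relative duality, $\DD\E'$ and $\DD f_+\E'\simeq f_+\DD\E'$ are $r$-overholonomic. So is the direct factor $\DD\E$. The same conclusion holds for each of the isocrystals $E_1$ above, which says that $\E$ is $(r+1)$-overholonomic.

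(3) After base change, $E'$ is still tame. By \ref{AB}(2) and \ref{inv}, it still satisfies the relevant condition (c). Thus $\E'$ remains overcoherent (resp.\ overholonomic), and so does the direct factor $\E$ of $f_+\E'$.
\end{proof}

\begin{rema}\label{rem-F}
Overholonomic modules on an arbitrary variety are defined by gluing over affine opens \cite[\S5]{C09}, and each smooth affine open has a frame with $X$ proper. So the theorem applies to every overconvergent isocrystal on every smooth variety.

A regular connection with a Frobenius structure has rational exponents \cite[13.4.5, 13.6.2]{K22}. Hence $\Exp(E)\subset\Q$ for every $F$-isocrystal $E$. With \ref{pot}, we recover \cite[7.4, 7.5]{C09} and the main theorem of \cite{CT}.
\end{rema}

For a devissable complex $\M$, let $\Exp(\M)$ be the union of the sets $\Exp(E)$ over its constituents $E$.

\begin{theo}\label{collapse}
Let $\M$ be an overcoherent, devissable complex on $\PP$, for instance a complex which is overcoherent after any base change. Suppose that its support is proper over $k$. The following conditions are equivalent:
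\begin{enumerate}
\item[(a)] $\M$ is overholonomic;
\item[(b)] $\DD\M$ is overcoherent;
\item[(c)] $\gamma^!\M$ is overholonomic for every morphism $\gamma$ from a formal curve to $\PP$;
\item[(d)] $\Exp(\M)$ contains no Liouville number.
\end{enumerate}
When they hold, $\M$ is overholonomic after any base change. In particular, if $\M$ is $1$-overholonomic, then it is overholonomic.
\end{theo}

\begin{proof}
By \ref{main} and d\'evissage, (d) implies that $\M$ is overholonomic after any base change. By \ref{rec-oh}, (a) implies (b) and (c). We keep the notation of \ref{rec-dev}.

Assume (c). Let $E$ be a constituent on $X_i\setminus T_i$ and let $\gamma$ be a test curve for it. The modules $\sp_*\gamma^*E$ and $\sp_*\gamma^*E^\vee$ are cohomology modules of $(\hdag c)\gamma^!\M$ and $(\hdag c)\DD\gamma^!\M$ respectively. They are therefore coherent, and \ref{curve} gives (d).

Assume (b), and put $\M_i=\RG_{X_i}\M$. These complexes are overcoherent. We show by induction on $i$ that $\DD\M_i$ is overcoherent, the case $i=0$ being (b).

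Suppose this known for $i$. For each constituent $E$ on $X_i\setminus T_i$, the modules $\sp_+E$ and $\sp_+E^\vee$ are cohomology modules of the overcoherent complexes $(\hdag T_i)\M_i$ and $(\hdag T_i)\DD\M_i$. By \ref{main}(1), $\Exp(E)$ contains no Liouville number. By \ref{main}(2), $(\hdag T_i)\M_i$ is then overholonomic, so its dual is overcoherent. Dualizing the triangle
\[
\M_{i+1}\to\M_i\to(\hdag T_i)\M_i\to\M_{i+1}[1]
\]
shows that $\DD\M_{i+1}$ is overcoherent. This completes the induction, and we have proved (d) along the way.
\end{proof}

\section{On the conjecture of stability under tensor products}

For $\beta\in\Z_p$, let $\mathcal K_\beta$ be the Kummer isocrystal on $(\mathbb G_m,\mathbb P^1)$, with a basis $v$ such that $\theta v=\beta v$. If $u$ is a unit on an open disc with $u(0)=1$, then $u^\beta$ converges on that disc. Along a test curve, $\mathcal K_\beta$ therefore has the exponent $q\beta$, where $q$ is the order of $\gamma^*t$ at $c$. By \ref{main} and \ref{inv}, $\mathcal K_\beta$ is overholonomic if and only if all the multiples of $\beta$ are non-Liouville.

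\begin{lemm}\label{dio}
Let $\alpha\in\Z_p\setminus\Q$ have only non-Liouville multiples. There is $\beta\in\Z_p$, with only non-Liouville multiples, such that $\alpha+\beta$ is not of type $1$.
\end{lemm}

\begin{proof}
For $x\in\Z_p$, let $b_x(m)$ be the least size of an integer congruent to $x$ modulo $p^m$. It is nondecreasing in $m$ and subadditive in $x$. A number $x$ is a non-Liouville non-integer if and only if $b_x(m)/m\to\infty$. If $x\notin\Z$, then $b_x(m)\ge p^{m-1}/2$ for infinitely many $m$; otherwise its least representatives would be eventually constant.

Put $\xi_0=0$. Choose $N_1<N_2<\cdots$ successively, and set $\xi_i=\xi_{i-1}+p^{N_i}$, in such a way that
\begin{gather*}
N_i\ge\xi_{i-1},\qquad b_{i!\alpha}(N_i)\ge p^{N_i-1}/2\ge2\,i!\,\xi_{i-1},\\
b_{i!\alpha}(m)\ge i\cdot i!\,(1+8p\,i!)\,m\quad\text{for all }m\ge N_i .
\end{gather*}
Let $\xi=\lim\xi_i$ and $\beta=\xi-\alpha$. Since $v_p(\xi-\xi_{i-1})=N_i\ge\xi_{i-1}$, the number $\xi=\alpha+\beta$ is not of type $1$.

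Let $N_i\le m\le N_{i+1}$. Since $\xi\equiv\xi_{i-1}\bmod p^{N_i}$, we have
\[
b_{i!\beta}(m)\ge b_{i!\beta}(N_i)\ge p^{N_i-1}/4\ge\xi_i/(8p).
\]
Since $\xi\equiv\xi_i\bmod p^m$, it follows that
\[
b_{i!\alpha}(m)\le b_{i!\beta}(m)+i!\,\xi_i\le(1+8p\,i!)\,b_{i!\beta}(m).
\]
Hence $b_{q\beta}(m)\ge b_{i!\beta}(m)/i!\ge im$ for $1\le q\le i$. So $b_{q\beta}(m)/m\to\infty$ for each $q\ge1$.
\end{proof}

\begin{theo}\label{tensor}
Let $\M$ be an overholonomic, devissable complex with proper support. The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\Exp(\M)\subset\Q$;
\item[(b)] $\M\boxtimes\NN$ is overholonomic for every overholonomic, devissable complex $\NN$ with proper support, on any formal scheme;
\item[(c)] $\M\boxtimes\sp_*\mathcal K_\beta$ is overcoherent whenever $\mathcal K_\beta$ is overholonomic.
\end{enumerate}
When they hold, the internal tensor product of $\M$ with such an $\NN$ on the same formal scheme is overholonomic. They hold in particular when $\M$ has a Frobenius structure.
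\end{theo}

\begin{proof}
Assume (a). By d\'evissage, it suffices to show that $E\boxtimes F$ is overholonomic for constituents $E$ of $\M$ and $F$ of $\NN$. By \ref{pot} and \ref{rec-isoc}(3), we may replace them by tame inverse images on alterations. Then $E\boxtimes F$ is tame. Along each test curve it has an exponent whose entries are sums $\alpha+\beta$ with $\alpha\in\Exp(\M)$ and $\beta\in\Exp(\NN)$.

Choose $q\ge1$ with $q\alpha\in\Z$. Since $q\beta\in\Exp(\NN)$, the number $q(\alpha+\beta)$ is non-Liouville by \ref{collapse}. So is $\alpha+\beta$, because $v_p(qx-ql)\ge v_p(x-l)$ for all $x$ and $l$. By \ref{inv} and \ref{main}, we obtain (b). Clearly (b) implies (c).

Suppose that (a) fails. Then some constituent $E$ has an irrational entry $\alpha$ in an exponent along a test curve $\gamma$. The positive multiples of $\alpha$ lie in $\Exp(\M)$, so they are non-Liouville by \ref{collapse}. Choose $\beta$ as in \ref{dio}. Then $\mathcal K_\beta$ is overholonomic.

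The module $\sp_*(\gamma^*E\otimes s^*\mathcal K_\beta)$ is a cohomology module of $(\hdag c)(\gamma,s)^!(\M\boxtimes\sp_*\mathcal K_\beta)$. It has an exponent with entry $\alpha+\beta$, so it is not coherent by \ref{curve}. Hence (c) fails.

Finally, the internal product is a shift of the extraordinary inverse image of the external product by the diagonal. The last assertion follows from \ref{rem-F}.
\end{proof}

\begin{coro}\label{counter}
There are two overholonomic modules on $\widehat{\mathbb P}^1_\V$, overholonomic after any base change, whose internal tensor product is not coherent and whose external tensor product is not overcoherent.
\end{coro}

\begin{proof}
Let $\alpha\in\Z_p$ be a square root of $1-8p$. It is algebraic and irrational. Choose $\beta$ as in \ref{dio}. By \ref{main}, $\mathcal K_\alpha$ and $\mathcal K_\beta$ are overholonomic after any base change. Their product is $\mathcal K_{\alpha+\beta}$, whose module is not coherent at $0$ by \ref{curve}. Restriction to the diagonal gives the assertion on the external product.
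\end{proof}

\end{document}
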